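\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ug}{\mathfrak{u}}
\newcommand{\dg}{\mathfrak{d}}
\newcommand{\sg}{\mathfrak{s}}
\newcommand{\ag}{\mathfrak{a}}
\newcommand{\bg}{\mathfrak{b}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Wr}{\mathsf{W}}
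\newcommand{\U}{{\rm U}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\IC}{{\rm IC}}
\newcommand{\HP}{{\rm HP}}
\newcommand{\IH}{{\rm IH}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Der}{{\rm Der}\,}
\newcommand{\Ind}{{\rm Ind}\,}
\newcommand{\Coind}{{\rm Coind}\,}
\newcommand{\ch}{{\rm ch}\,}
\newcommand{\ord}{{\rm ord}}
\newcommand{\sgn}{{\rm sgn}}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{\Large\bf Center at the critical level and Poisson traces\\
on slices in the affine Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the zeroth Poisson homology, with its grading, for all transversal slices
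between Schubert varieties in the affine Grassmannian of a simply laced group.
The answer is given by graded multiplicities in local Weyl modules. This proves the conjectures
of Etingof and Schedler and of Proudfoot for these varieties. The traces are
obtained from the Feigin--Frenkel center and its spherical modules,
which we identify with multiplicity spaces of the level one representations.
\end{abstract}

\section{Introduction}
\label{sec:int}

The vacuum module over the affine Kac--Moody algebra $\wh\g$ of a simple Lie algebra $\g$ has
nonconstant $\g[t]$-invariants only at the critical level. They form the
Feigin--Frenkel center $\z(\wh\g)$, which B.~Feigin and E.~Frenkel~\cite{ff:ak} showed to be
a polynomial algebra; see also \cite{f:lc}. In type $A$,
N.~Jing, S.~Ko\v{z}i\'{c}, A.~Molev and F.~Yang~\cite{jkmy:cq} extended this theorem to the
quantum affine vertex algebra of P.~Etingof and D.~Kazhdan~\cite{ek:ql5}. Their central elements
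are traces of products of generator matrices of the dual Yangian. Under the pairing
with the Yangian, such elements become characters of finite-dimensional modules.
One is thus led to view the center as a space of traces, and to ask which
traces descend to a given quotient of the Yangian.

A distinguished family of quotients, the truncated Yangians, was introduced by
J.~Kamnitzer, B.~Webster, A.~Weekes and O.~Yacobi~\cite{kwwy:ys}. Together with their shifted
versions they quantize the transversal slices $X^{\la}_{\mu}$ between Schubert varieties
in the affine Grassmannian. These slices are Coulomb branches of quiver gauge
theories \cite{bfn:cb}, and in type $A$ they are also Nakajima quiver varieties \cite{mv:qv}.
The classical counterpart of a trace on a quantization of an affine Poisson variety $X$ is a
{\em Poisson trace}, that is, a linear function on
\[
\HP_0(X)=\CC[X]\big/\{\CC[X],\CC[X]\}.
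\]
The dimension of this space bounds the number of finite-dimensional irreducible modules over
every quantization of $X$.

Two conjectures predict $\HP_0(X)$. P.~Etingof and T.~Schedler~\cite{es:pt} attached to $X$ a
$\Dc$-module $M(X)$ which controls the Poisson traces. They conjectured in \cite{es:sp} that
for a symplectic resolution $\pi:\wt X\to X$ it is isomorphic to the direct image $\pi_*\om_{\wt X}$,
so that $\HP_0(X)\cong{\rm H}^{\dim X}(\wt X)$. This is known for nilpotent cones and their Slodowy
slices \cite{es:tw}, where it rests on the work of R.~Hotta and M.~Kashiwara~\cite{hk:ih},
for symmetric powers of surfaces \cite{es:sp} and for hypertoric varieties \cite{ps:pd};
see the survey \cite{es:su}. N.~Proudfoot~\cite{p:hp} conjectured that, as a graded space,
$\HP_0(X)$ is the intersection cohomology of the symplectic dual cone, and proved this
for hypertoric varieties. For the slices $X^{\la}_{\mu}$ both conjectures were, to our knowledge,
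open apart from special cases such as those just listed.

In this paper we compute $\HP_0(X^{\la}_{\mu})$ for every simply laced $\g$ and all
dominant weights $\mu\leqslant\la$. Let $W(\la)=\bigoplus_j W(\la)_j$ be the local Weyl module
over $\g[t]$, and let $E_{\mu}$ be the irreducible $\g$-module with the highest weight $\mu$.
We prove (Theorem~\ref{thm:hp}) that the Hilbert series of $\HP_0(X^{\la}_{\mu})$ equals
\begin{equation}\label{mlm}
m_{\la\mu}(q)=\sum_{j\geqslant 0}\,\big[W(\la)_j:E_{\mu}\big]\,q^{\,d-j},\qquad
d=\frac{(\la,\la)-(\mu,\mu)}{2},
\end{equation}
and we decompose the $\Dc$-module $M(X^{\la}_{\mu})$ into simple summands.
The Etingof--Schedler conjecture follows for every slice which has a symplectic resolution,
and Proudfoot's conjecture follows for all slices. We also get a bound for the space of traces on
every quantization.

The traces come from the critical level. For $\mu=0$ the result can be stated
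in terms of the center alone. Applying elements of $\z(\wh\g)$ to the highest vector of the
basic representation gives a bijection of $\z(\wh\g)$ onto the $\g$-invariants of that representation.
The elements which land in the Demazure module associated with $\la$ are precisely
the Poisson traces on $X^{\la}_0$ (Corollary~\ref{cor:ff}).

The proof compares two adjacent levels. We first realize Poisson traces as invariant
sections of intersection cohomology $\Dc$-modules at the critical level. We then
multiply these sections by sections of the level one line bundle. This lowers the level by one,
and at the new level all Weyl modules are irreducible. As a result, a trace is determined by a
single vector of a level one representation, and this vector detects the support of the trace.

Several ingredients are due to others. At the critical level we rely on a theorem of
A.~Beilinson and V.~Drinfeld~\cite{bd:qh}, and at both levels on the exactness theorem of
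E.~Frenkel and D.~Gaitsgory~\cite{fg:dm}. Level one Demazure modules were used by
X.~Zhu~\cite{z:ad} to describe torus fixed subschemes of Schubert varieties, and then in
\cite{ktwwy:hw} to study Hikita's conjecture for the slices. The shift of level by the basic
representation is the mechanism of the coset construction of $\mathcal W$-algebras \cite{acl:wa}.
A relation between vacuum modules and the Poisson geometry of the negative loop group also appears
in the recent work of K.~Zeng~\cite{ze:ce}. Our argument does not cover the
Lie algebras which are not simply laced; see Remark~\ref{rem:nsl}.

\section{Poisson traces on slices}
\label{sec:sl}
\setcounter{equation}{0}

After fixing the notation, we express the Poisson traces on a slice as invariant sections of a
$\Dc$-module on the affine Grassmannian. General references for the geometry are
\cite{k:km} and \cite{z:ia}.

\subsection{Affine Grassmannian and level one modules}
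\label{subsec:ag}

Let $\g$ be a simply laced simple Lie algebra over $\CC$ of rank $r$, with the root system $\De$,
root lattice $Q$, Weyl group $\Wr$ and Coxeter number $h$. Normalize the invariant form by $(\al,\al)=2$
for $\al\in\De$ and use it to identify weights with coweights. Then
\begin{equation}\label{cox}
\sum_{\al>0}(\al,\eta)\,\al=h\,\eta
\end{equation}
for any weight $\eta$. We let $\rho$ be the half-sum of the positive roots and set
\[
c(\mu)=\frac{(\mu,\mu+2\rho)}{2},\qquad \phi(q)=\prod_{n\geqslant 1}(1-q^n).
\]
All gradings come from the loop rotation, with $\deg x\,t^n=-n$ for $x\in\g$, and may take values in a coset of $\ZZ$.
In characters the degree is recorded by the power of $q$.

Let $G$ be the adjoint group of $\g$, let $\wt G$ be its simply connected cover, and set $K=\wt G[[t]]$.
Fix a coset of $Q$ in the weight lattice. The weights $\la,\mu,\nu,\eta$ will belong to this coset,
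and the first three will be dominant. Denote by $\Gr$ the corresponding connected component of
$G((t))/G[[t]]$. The $K$-orbit $\Gr^{\la}$ of the point $t^{\la}$ has dimension $2(\rho,\la)$. Its
closure $Y_{\la}$ is a normal projective variety, the union of the $\Gr^{\nu}$ with $\nu\leqslant\la$,
and $\Gr$ is the inductive limit of the $Y_{\la}$.

We write $\IC_{\la}$ for the
intersection cohomology $\Dc$-module of $Y_{\la}$. By \cite{l:sc} and \cite{mv:gl}, every
$K$-equivariant coherent $\Dc$-module on $Y_{\la}$ is a finite direct sum of the modules $\IC_{\nu}$, and
convolution corresponds to the tensor product of the $\g$-modules $E_{\nu}$. Moreover, the stalk of $\IC_{\mu}$ at $t^{\eta}$ has
Euler characteristic $(-1)^{2(\rho,\mu)}\,n_{\mu}(\eta)$, where $n_{\mu}(\eta)$ is the multiplicity
of the weight $\eta$ in $E_{\mu}$.

Let $H$ be the irreducible integrable $\wh\g$-module of level one whose weights are the $-\eta$.
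By the Frenkel--Kac construction \cite{fk:br}, it is graded so that
\[
\ch H=\phi(q)^{-r}\sum_{\eta}e^{-\eta}\,q^{(\eta,\eta)/2}.
\]
The Weyl character and denominator formulas then give
\begin{equation}\label{branch}
\ch(H\ot E_{\mu})^{\g}=q^{(\mu,\mu)/2}\,p_{\mu}(q),\qquad
p_{\mu}(q)=\phi(q)^{-r}\prod_{\al>0}\big(1-q^{(\mu+\rho,\al)}\big).
\end{equation}
Let $v_{\eta}\in H$ be an extremal vector of weight $-\eta$ and degree $(\eta,\eta)/2$.
There is an equivariant embedding $\Gr\to\PP(H)$ which takes $t^{\eta}$ to the line $\CC v_{\eta}$. Denote by
$\Lc$ the pullback of $\Oc(1)$, and by $D(\la)=\U(\g[t])\,v_{\la}$ the Demazure module. These modules exhaust $H$, and
$D(\la)\subset D(\la')$ for $\la\leqslant\la'$. We need three known facts about them.

\begin{enumerate}
\item[(a)] We have $Y_{\la}\subset\PP(D(\la))$ and $\Ga(Y_{\la},\Lc)=D(\la)^*$; see \cite[Ch.~8]{k:km}.
\item[(b)] Let $\la\leqslant\la'$ and let $I\subset\Oc_{Y_{\la'}}$ be the ideal sheaf of $Y_{\la}$. Then $I\ot\Lc$
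is generated by the subspace $D(\la)^{\perp}\subset D(\la')^*$. This is a consequence
of the standard monomial theory for Kac--Moody algebras \cite{l:cm}.
\item[(c)] After twisting by the Chevalley involution, $D(\la)$ becomes the local Weyl module $W(\la)$, and its
component of degree $(\la,\la)/2-j$ becomes $W(\la)_j$. If $\la=\la_1+\dots+\la_n$ is a sum of fundamental weights, then
$W(\la)\cong W(\la_1)\ot\dots\ot W(\la_n)$ as $\g$-modules; see \cite{fl:wm}.
\end{enumerate}

In the notation \eqref{mlm}, fact (c) gives
\begin{equation}\label{dem}
\ch\big(D(\la)\ot E_{\mu}\big)^{\g}=q^{(\mu,\mu)/2}\,m_{\la\mu}(q).
\end{equation}
If $\mu\leqslant\la$, then $v_{\mu}\in D(\la)$. Comparison with \eqref{branch} shows that in this case
$m_{\la\mu}(q)$ is a polynomial in $q$ with constant term $1$.

\subsection{Hamiltonian vector fields}
\label{subsec:hv}

We use the Poisson structure on the slices defined in \cite{kwwy:ys}. The Lie algebra $\dg=\g((t^{-1}))$ with the residue form is the direct
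sum of the Lagrangian subalgebras $\dg_+=\g[t]$ and $\dg_-=t^{-1}\g[[t^{-1}]]$. We write
$a=a_++a_-$ accordingly. The varieties $Y_{\la}$ are closed subschemes of the thick Grassmannian
$G((t^{-1}))/G[t]$. The stabilizer $\sg_y\subset\dg$ of its point $y$ is Lagrangian, so that the cotangent
space at $y$ is identified with $\sg_y$. The Hamiltonian vector field $\xi_f$ of a function $f$ is given at $y$ by the action of the element
$df(y)_+\in\dg_+$ or, equivalently, of the element $-df(y)_-\in\dg_-$.

Fix $\mu\leqslant\la$ and set
\[
\n=\Ad(t^{\mu})\,\dg_-=\ug\oplus\n_-,\qquad \ug=\n\cap\dg_+,\qquad \n_-=\n\cap\dg_-.
\]
Let $N$, $U$ and $N_-$ be the corresponding groups. The group $U$ is unipotent of dimension $2(\rho,\mu)$,
and $N=UN_-$ acts simply transitively on an open neighborhood of $t^{\mu}$. The orbit $\Xc=N_-\,t^{\mu}$
coincides with the orbit of the group of $\dg_-$. The {\em slice} is the affine variety
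\[
X=X^{\la}_{\mu}=Y_{\la}\cap\Xc.
\]
The action map identifies $U\times X$ with an open subset of $Y_{\la}$. In particular, $X$ is normal and irreducible.
The loop rotation contracts $X$ to the point $t^{\mu}$, and so defines a nonnegative grading on $\CC[X]$ whose
degree zero part is $\CC$. The two descriptions of $\xi_f$ show that this field is tangent to $Y_{\la}$
and to $\Xc$. Thus $X$ is a Poisson variety, and the bracket has degree $-1$.

Let $\ag\subset\Der\Oc_{Y_{\la}}$ be the $\Oc_{Y_{\la}}$-submodule generated by the vector fields of $\g[t]$.
Let $\bg\subset\Der\Oc_X$ be the $\Oc_X$-submodule generated by the Hamiltonian vector fields.

\begin{lem}\label{lem:fol}
The restriction of $\ag$ to $U\times X$ is the direct sum of the pullbacks of the tangent sheaf $\Tc_U$ and of $\bg$.
\end{lem}

\begin{proof}
The sheaf $\ag$ is $U$-stable and contains the pullback of $\Tc_U$. Hence it has the required form,
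with $\bg$ replaced by a certain submodule $\bg'\subset\Der\Oc_X$. This submodule is generated by
the components along $X$ of the vector fields of $\g[t]$, taken on $\{1\}\times X$.

Each $\xi_f$ is a linear combination of
vector fields of $\g[t]$ with function coefficients, and it is tangent to $X$. So $\bg\subset\bg'$.
Conversely, take $a\in\g[t]$. For $y=g\,t^{\mu}$ with $g\in N_-$ we have $\sg_y=\Ad(g\,t^{\mu})\,\dg_+$ and
$\Ad(g)\,\n=\n$, so that $\dg=\ug\oplus\n_-\oplus\sg_y$. Write
\[
a=u(y)+b(y)+s(y)
\]
according to this decomposition. The component of $a$ along $X$ is the vector field of $a-u(y)$.
Since $u(y)\in\dg_+$ and $b(y)\in\dg_-$, we have $a-u(y)=s(y)_+$.
The element $\Ad(g\,t^{\mu})^{-1}s(y)$ is the $\dg_+$-component of $\Ad(g\,t^{\mu})^{-1}a$. It depends regularly on $y$
and has bounded degree in $t$. Therefore $s$ is a regular covector field along $\Xc$, equal to a finite sum
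$\sum_i f_i\,dg_i$. The vector field of $s_+$ is then $\sum_if_i\,\xi_{g_i}$, and so $\bg'\subset\bg$.
\end{proof}

In particular, the symplectic leaves of $X$ are the intersections $\Xc\cap\Gr^{\nu}$ with $\mu\leqslant\nu\leqslant\la$.
The complement of the open leaf has codimension at least two.

\subsection{Traces as invariant sections}
\label{subsec:ti}

All $\Dc$-modules are right modules. If a variety $Y$ is embedded as a closed subvariety into a smooth variety $Z$, then a $\Dc$-module on $Y$ is a
$\Dc_Z$-module $\Nc$ supported on $Y$. We write $\Nc_Y$ for its subsheaf annihilated by the ideal of $Y$. This
$\Oc_Y$-module does not depend on $Z$; see \cite[Sec.~7.10]{bd:qh}. Derivations of $\Oc_Y$ act on $\Nc_Y$ from the
right, through arbitrary local lifts to $Z$.

Suppose that $Y$ is normal, and let $\om_Y$ be the direct image of the canonical sheaf of its smooth locus.
A derivation $\xi$ acts on $\om_Y$ from the right as minus the Lie derivative. On both $\om_Y$ and $\Nc_Y$ we have
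\begin{equation}\label{right}
n\cdot(f\xi)=(nf)\cdot\xi,\qquad f\in\Oc_Y.
\end{equation}
For a submodule $\mathfrak c\subset\Der\Oc_Y$ define $M(Y,\mathfrak c)$ as the quotient of $\om_Y\ot_{\Oc_Z}\Dc_Z$ by the submodule generated by the sections
$\om\ot\xi-(\om\cdot\xi)\ot1$ with $\xi\in\mathfrak c$. This is a coherent $\Dc$-module on $Y$, and
\begin{equation}\label{univ}
\Hom_{\Dc}\big(M(Y,\mathfrak c),\Nc\big)=
\{\vp\in\Hom_{\Oc_Y}(\om_Y,\Nc_Y)\ |\ \vp\ \text{commutes with all}\ \xi\in\mathfrak c\}.
\end{equation}
By \eqref{right}, it is enough to impose the condition for a set of generators of $\mathfrak c$.

For the slice $X$, the Liouville form of the open leaf generates $\om_X$ and is annihilated by the Hamiltonian vector fields.
Hence the right hand side of \eqref{univ} for $M(X,\bg)$ is the space of sections of $\Nc_X$ annihilated by all $\xi_f$. This
is the defining property of the Etingof--Schedler module \cite{es:pt}, so that $M(X)=M(X,\bg)$.
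If $\delta$ is the delta module at $t^{\mu}$, then $\delta_X$ is the graded dual of $\CC[X]$. Therefore
\begin{equation}\label{hpd}
\Hom_{\Dc}\big(M(X),\delta\big)=\HP_0(X)^*,
\end{equation}
where the star denotes the graded dual.

For an integer $k$ set
\[
\Ga_k(\mu)=\Ga(\Gr,\IC_{\mu}\ot\Lc^k)=\bigcup_{\la}\,\Ga\big(Y_{\la},(\IC_{\mu})_{Y_{\la}}\ot\Lc^k\big).
\]
This is a graded $\wh\g$-module of level $-k$, on which the action of $\g[[t]]$ comes from the action of $K$.
The critical level corresponds to $k=h$. Introduce the spaces of invariants
\[
\z^{\mu}=\Ga_h(\mu)^K\qquad\text{and}\qquad
\z^{\mu}_{\la}=\Ga\big(Y_{\la},(\IC_{\mu})_{Y_{\la}}\ot\Lc^h\big)^K.
\]
Thus $\z^{\mu}$ is the union of the $\z^{\mu}_{\la}$, and $\z^{\mu}_{\la}$ consists of the elements annihilated by the ideal of $Y_{\la}$.
For $\mu=0$ the module $\Ga_h(0)$ is the vacuum module $V_{\rm cri}$ at the critical level, and $\z^0=\z(\wh\g)$.

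\begin{prop}\label{prop:tr}
The spaces $\z^{\nu}_{\la}$ are finite-dimensional, and
\begin{equation}\label{mx}
M(X^{\la}_{\mu})\cong\bigoplus_{\mu\leqslant\nu\leqslant\la}(\z^{\nu}_{\la})^*\ot\IC(X^{\nu}_{\mu}).
\end{equation}
There is an isomorphism $\z^{\mu}_{\la}\cong\HP_0(X^{\la}_{\mu})^*$ which preserves the gradings up to an overall shift.
\end{prop}

\begin{proof}
Put $Y=Y_{\la}$ and $Z=\PP(D(\la))$. First we note that $\om_Y\cong\Lc^{-h}$ as $K$-equivariant sheaves; cf.~\cite{bd:qh}. The tangent space of
$\Gr^{\la}$ at $t^{\la}$ is spanned by the root vectors $x_{\al}t^n$ with $0\leqslant n<(\al,\la)$. By \eqref{cox}, the fiber of
$\om_Y$ at this point has weight $-h\la$. The fiber of $\Lc^{-1}$ is $\CC v_{\la}$, of weight $-\la$. The stabilizer of $t^{\la}$
is connected, so the two equivariant line bundles agree on $\Gr^{\la}$. The isomorphism extends to $Y$, because $Y$ is normal and
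the boundary has codimension at least two. It is unique up to a scalar, and hence homogeneous.

Now set $M_{\la}=M(Y,\ag)$. The group $K$ acts on this module diagonally. For $a\in\g[t]$ and $P\in\Dc_Z$, the derivative of this action takes $\om\ot P$ to
\[
-(\om\cdot a)\ot P+\om\ot[a,P]=-(\om\ot P)\,a,
\]
where we used the defining relations. So $M_{\la}$ is a $K$-equivariant coherent $\Dc$-module, and it is a
finite direct sum of the $\IC_{\nu}$. Since $K$ is connected, \eqref{univ} gives
\[
\Hom_{\Dc}(M_{\la},\IC_{\nu})=\Hom_{\Oc_Y}\big(\Lc^{-h},(\IC_{\nu})_Y\big)^K=\z^{\nu}_{\la}.
\]
Hence $M_{\la}\cong\bigoplus_{\nu}(\z^{\nu}_{\la})^*\ot\IC_{\nu}$.

Restrict this decomposition to $U\times X$. By Lemma~\ref{lem:fol}, the module $M_{\la}$ becomes
$M(U,\Tc_U)\boxtimes M(X,\bg)=\om_U\boxtimes M(X)$. The module $\IC_{\nu}$ becomes $\om_U\boxtimes\IC(X^{\nu}_{\mu})$
if $\nu\geqslant\mu$, and it becomes zero otherwise. This proves \eqref{mx}. The modules $\IC(X^{\nu}_{\mu})$ are
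simple and pairwise non-isomorphic, and $\IC(X^{\mu}_{\mu})=\delta$. So the restriction map is an isomorphism
\[
\Hom_{\Dc}(M_{\la},\IC_{\mu})\to\Hom_{\Dc}\big(M(X),\delta\big).
\]
It is homogeneous, since the loop rotation preserves the decomposition $U\times X$. It remains to apply \eqref{hpd}.
\end{proof}

\section{Modules at and below the critical level}
\label{sec:ml}
\setcounter{equation}{0}

Our next goal is to describe the modules $\Ga_k(\mu)$ for $k=h$ and $k=h+1$. The following
results will be used. By \cite{fg:dm}, for $k\geqslant h$ the functor $\Nc\mapsto\Ga(\Gr,\Nc\ot\Lc^k)$ is exact on the
category of $\Dc$-modules on $\Gr$. By \cite[Theorem~5.4.8]{bd:qh}, the $\wh\g$-module $\Ga_h(\mu)$ is
isomorphic to a direct sum of copies of $V_{\rm cri}$; see also \cite{r:gp}.

\subsection{Characters}
\label{subsec:ch}

Characters will be expanded in the direction of the negative affine roots. Set
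\[
R_0=\phi(q)^r\prod_{n\geqslant1}\prod_{\al\in\De}(1-q^ne^{\al})\qquad\text{and}\qquad
R=R_0\prod_{\al>0}(1-e^{-\al}),
\]
so that $\ch V_{\rm cri}=R_0^{-1}$.

\begin{lem}\label{lem:ch}
For $k\geqslant h$ we have
\begin{equation}\label{chk}
\ch\Ga_k(\mu)=R^{-1}\sum_{\eta}\sum_{w\in\Wr}\sgn(w)\,n_{\mu}(\eta)\,
e^{(k-h)\eta+w\rho-\rho}\,q^{-(k-h)(\eta,\eta)/2-(w\rho,\eta)}.
\end{equation}
\end{lem}

\begin{proof}
Let $C_{\eta}$ be the orbit of $t^{\eta}$ under the Iwahori subgroup associated with the positive roots.
It is an affine space. Denote by $J_{\eta}$ the direct image of $\om_{C_{\eta}}$ in $\Gr$. In the Grothendieck group of
$\Dc$-modules which are equivariant for the Iwahori subgroup and the loop rotation, comparison of
the Euler characteristics of stalks gives
\begin{equation}\label{gro}
[\IC_{\mu}]=\sum_{\eta}(-1)^{2(\rho,\mu)+\dim C_{\eta}}\,n_{\mu}(\eta)\,[J_{\eta}].
\end{equation}

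The tangent space $T$ of $\Gr$ at $t^{\eta}$ has the weights $\be=e^{\al}q^{-n}$ with $n<(\al,\eta)$. Here $\al$ runs over
$\De$ and over $r$ copies of the zero weight. The fiber of $\Lc$ at $t^{\eta}$ has the weight $e^{\eta}q^{-(\eta,\eta)/2}$.
Filter $J_{\eta}$ by the order of derivatives normal to $C_{\eta}$. Each weight $\be$ normal to $C_{\eta}$ contributes the
factor $(1-\be)^{-1}$ to the character of the sections. Each weight $\be$ tangent to $C_{\eta}$ contributes
$\be^{-1}(1-\be^{-1})^{-1}=-(1-\be)^{-1}$. Hence
\begin{equation}\label{chj}
\ch\Ga(\Gr,J_{\eta}\ot\Lc^k)=(-1)^{\dim C_{\eta}}\,e^{k\eta}\,q^{-k(\eta,\eta)/2}\prod_{\be}(1-\be)^{-1},
\end{equation}
where the product is over all weights of $T$.

For a positive root $\al$ put $a=(\al,\eta)$. The factors of this product associated with $\pm\al$
differ from the corresponding factors of $R_0^{-1}$ by
\[
(-1)^a\,e^{-a\al}\,q^{a(a-1)/2}\,\frac{1-e^{-\al}q^a}{1-e^{-\al}},
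\]
for either sign of $a$. Multiply these expressions over $\al>0$, and use \eqref{cox} and the Weyl denominator formula to get
\[
\prod_{\be}(1-\be)^{-1}=(-1)^{2(\rho,\eta)}\,R^{-1}\,e^{-h\eta}\,q^{h(\eta,\eta)/2}
\sum_{w\in\Wr}\sgn(w)\,e^{w\rho-\rho}\,q^{-(w\rho,\eta)}.
\]
Since $\mu-\eta\in Q$, the integers $2(\rho,\mu)$ and $2(\rho,\eta)$ have the same parity. Now \eqref{chk} follows from
\eqref{gro}, \eqref{chj} and the exactness of the functor of global sections.
\end{proof}

\begin{prop}\label{prop:cri}
We have $\ch\z^{\mu}=q^{-(\rho,\mu)}\,p_{\mu}(q)$.
\end{prop}

\begin{proof}
For $k=h$ the sum over $\eta$ in \eqref{chk} does not depend on $w$. Using the principal specialization of $\ch E_{\mu}$ we get
\[
\ch\Ga_h(\mu)=R_0^{-1}\sum_{\eta}n_{\mu}(\eta)\,q^{-(\rho,\eta)}=R_0^{-1}\,q^{-(\rho,\mu)}\,\frac{p_{\mu}(q)}{p_0(q)}.
\]
Since $\Ga_h(\mu)$ is a direct sum of copies of $V_{\rm cri}$, the space $\z^{\mu}=\Hom_{\wh\g}\big(V_{\rm cri},\Ga_h(\mu)\big)$ is a free module over
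the algebra $\z(\wh\g)={\rm End}_{\wh\g}V_{\rm cri}$. Moreover, the evaluation map
$V_{\rm cri}\ot_{\z(\wh\g)}\z^{\mu}\to\Ga_h(\mu)$ is an isomorphism of graded spaces. The grading of $\z^{\mu}$ is bounded below,
so this module has a homogeneous basis. Therefore
\[
\ch\Ga_h(\mu)=R_0^{-1}\,\ch\z^{\mu}\big/\ch\z(\wh\g).
\]
Let $e_1,\dots,e_r$ be the exponents of $\g$. By the Feigin--Frenkel theorem,
\[
\ch\z(\wh\g)=\prod_{i=1}^r\prod_{n>e_i}(1-q^n)^{-1}=p_0(q),
\]
which completes the proof.
\end{proof}

\subsection{Weyl modules at the level $-h-1$}
\label{subsec:wm}

Let $P$ be a $\g$-module in the category $\Oc$. For a given level $\ka-h$ denote by $\Ind P$ the induced $\wh\g$-module,
isomorphic to $\U(t^{-1}\g[t^{-1}])\ot P$ as a vector space. Denote by $\Coind P$ the graded coinduced module,
isomorphic to $\U(t\g[t])^*\ot P$. There is a unique homomorphism of graded modules
\[
\theta_P:\Ind P\to\Coind P
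\]
which is the identity on $P$. The {\em Weyl module} is $\Ind E_{\mu}$. The next lemma is an instance of
Jantzen's method \cite{j:kf} for contravariant forms on induced modules. We include a proof for completeness.

\begin{lem}\label{lem:weyl}
For $\ka=-1$ the map $\theta_{E_{\mu}}$ is an isomorphism. In particular, the space of $t\g[t]$-invariants of $\Ind E_{\mu}$
equals $E_{\mu}$.
\end{lem}

\begin{proof}
Use bases of the enveloping algebras formed by ordered monomials. On each graded weight space the determinant of $\theta_P$ is a polynomial in $\ka$.
The matrix entry for monomials of lengths $a$ and $b$ has degree at most $\min\{a,b\}$ in $\ka$. For $a=b$ the
coefficients of $\ka^a$ form the nondegenerate pairing of symmetric powers given by the cocycle of $\wh\g$. So the leading coefficient of the determinant is
a nonzero number which does not depend on the action of $\g$ on $P$.

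Let $\ord(P)$ be the formal character whose coefficients
are the orders of vanishing of these determinants at $\ka=-1$. Both $\Ind$ and $\Coind$ are exact functors and $\theta$ is
natural in $P$. Hence $\ord(P)$ is additive on short exact sequences.

Let $P=M(\zeta)$ be a Verma module over $\g$, so that $\Ind P$ is a Verma module over $\wh\g$. Its Shapovalov determinant
is the product of $\det\theta_P$ and of Shapovalov determinants of $P$, which do not involve $\ka$. By the observation on the leading
coefficient, $\det\theta_P$ is, up to a constant, the product of those factors in the Kac--Kazhdan formula \cite{kk:sr}
which involve $\ka$. This is a polynomial identity in $\zeta$ and $\ka$, so it holds for all $\zeta$.
The imaginary roots contribute powers of $\ka$. The real roots contribute the factors
\[
(\zeta+\rho,\al)+n\ka-m,\qquad \al\in\De,\quad m,n\geqslant1,
\]
with the exponents given by the coefficients of $q^{mn}e^{\zeta-m\al}R^{-1}$. The class of $E_{\mu}$ is the alternating sum of the classes
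of the modules $M\big(w(\mu+\rho)-\rho\big)$, and so
\[
\ord(E_{\mu})=R^{-1}\sum\sgn(w)\,q^{mn}\,e^{w(\mu+\rho)-m\al-\rho}.
\]
The sum is over $w\in\Wr$, $\al\in\De$ and $m,n\geqslant1$ such that $\big(w(\mu+\rho),\al\big)=m+n$.
The involution $(w,\al,m,n)\mapsto(s_{\al}w,-\al,n,m)$ preserves this condition. It also preserves the monomial, because
$s_{\al}w(\mu+\rho)+n\al=w(\mu+\rho)-m\al$, and it changes the sign. Thus $\ord(E_{\mu})=0$, which proves the first claim.
The second claim follows, since the space of $t\g[t]$-invariants of $\Coind P$ is $P$.
\end{proof}

\begin{prop}\label{prop:neg}
The module $\Ga_{h+1}(\mu)$ is isomorphic to the Weyl module $\Ind E_{\mu}$. Its space of $t\g[t]$-invariants is
the lowest graded component, which has degree $-c(\mu)$.
\end{prop}

\begin{proof}
For $k=h+1$ the monomial in \eqref{chk} equals $e^{\xi-\rho}\,q^{((\rho,\rho)-(\xi,\xi))/2}$ with $\xi=\eta+w\rho$. It depends only on
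$\xi$. By the Weyl character formula,
\[
\sum_{\eta}\sum_{w\in\Wr}\sgn(w)\,n_{\mu}(\eta)\,e^{\eta+w\rho}=\sum_{w\in\Wr}\sgn(w)\,e^{w(\mu+\rho)}.
\]
Hence $\ch\Ga_{h+1}(\mu)=q^{-c(\mu)}R_0^{-1}\,\ch E_{\mu}$. The lowest graded component is therefore a copy of $E_{\mu}$, and it is
annihilated by $t\g[t]$. We get a homomorphism $\Ind E_{\mu}\to\Ga_{h+1}(\mu)$. Any nonzero submodule of $\Ind E_{\mu}$ contains
a nonzero $t\g[t]$-invariant vector, so this homomorphism is injective by Lemma~\ref{lem:weyl}. It is bijective because the characters agree.
\end{proof}

\section{Traces and Demazure modules}
\label{sec:td}
\setcounter{equation}{0}

We now combine the results for the two levels. This will determine the spaces $\z^{\mu}_{\la}$, and hence
the Poisson traces on all slices.

\subsection{Multiplication by level one sections}
\label{subsec:ml}

Denote by $p:\Ga_{h+1}(\mu)\to E_{\mu}$ the projection onto the lowest graded component. Let $s\in\z^{\mu}$, and choose $\la'$ such that
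$s\in\z^{\mu}_{\la'}$. Multiplication by $s$ is a $K$-equivariant map
\[
D(\la')^*=\Ga(Y_{\la'},\Lc)\to\Ga_{h+1}(\mu),\qquad \si\mapsto\si s.
\]
Its composition with $p$ is an element
\[
\Phi(s)\in\Hom_{\g}\big(D(\la')^*,E_{\mu}\big)\subset(H\ot E_{\mu})^{\g},
\]
which does not depend on the choice of $\la'$. If $s$ has degree $n$, then $\Phi(s)$ has degree $n+c(\mu)$.

\begin{thm}\label{thm:phi}
The map $\Phi:\z^{\mu}\to(H\ot E_{\mu})^{\g}$ is bijective. For every $\la$ it restricts to an isomorphism
\[
\z^{\mu}_{\la}\cong\big(D(\la)\ot E_{\mu}\big)^{\g}.
\]
\end{thm}

\begin{proof}
Let $s\in\z^{\mu}_{\la'}$ and let $\Sigma\subset D(\la')^*$ be a $\g[t]$-submodule. We claim that
\begin{equation}\label{key}
\Phi(s)\big|_{\Sigma}=0\qquad\text{if and only if}\qquad\Sigma\,s=0.
\end{equation}
The `if' part is clear. Suppose that $\Sigma\,s\ne0$. This is a $\g[t]$-submodule of $\Ga_{h+1}(\mu)$, on which $t\g[t]$ acts nilpotently.
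So it contains a nonzero $t\g[t]$-invariant vector. By Proposition~\ref{prop:neg}, this vector lies in the lowest graded component,
where $p$ is injective. Hence $\Phi(s)$ does not vanish on $\Sigma$, and \eqref{key} follows.

Take $\Sigma=D(\la')^*$ in \eqref{key}. These sections generate $\Lc$ on $Y_{\la'}$, so $\Phi(s)=0$ implies $s=0$. Thus $\Phi$ is injective.
By Proposition~\ref{prop:cri}, its image has the character
\[
q^{c(\mu)-(\rho,\mu)}\,p_{\mu}(q)=q^{(\mu,\mu)/2}\,p_{\mu}(q).
\]
By \eqref{branch}, this is the character of $(H\ot E_{\mu})^{\g}$, and so $\Phi$ is bijective.

Finally, given $s$ and $\la$, choose $\la'\geqslant\la$ and take $\Sigma=D(\la)^{\perp}$. Then $\Phi(s)$ belongs to $D(\la)\ot E_{\mu}$ if and only if it vanishes on
$\Sigma$. By \eqref{key}, this means that $\Sigma\,s=0$. By fact (b) of Sec.~\ref{subsec:ag}, the last condition holds if and only if
$s$ is annihilated by the ideal of $Y_{\la}$, that is, $s\in\z^{\mu}_{\la}$.
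\end{proof}

\begin{thm}\label{thm:hp}
Let $\g$ be simply laced and let $\mu\leqslant\la$ be dominant weights. Then
\begin{equation}\label{hilb}
\sum_{n\geqslant0}q^n\dim\HP_0(X^{\la}_{\mu})_n=m_{\la\mu}(q),
\end{equation}
with $m_{\la\mu}(q)$ defined in \eqref{mlm}. Moreover,
\begin{equation}\label{mdec}
M(X^{\la}_{\mu})\cong\bigoplus_{\mu\leqslant\nu\leqslant\la}\IC(X^{\nu}_{\mu})^{\oplus\,[W(\la):E_{\nu}]}.
\end{equation}
\end{thm}

\begin{proof}
By Theorem~\ref{thm:phi} and \eqref{dem}, we have $\ch\z^{\nu}_{\la}=q^{-(\rho,\nu)}\,m_{\la\nu}(q)$.
Proposition~\ref{prop:tr} now gives \eqref{mdec}, and it gives \eqref{hilb} up to a power of $q$. The point $t^{\mu}$ is a
symplectic leaf, so all Poisson brackets vanish there. Hence the left hand side of \eqref{hilb} is a polynomial with constant term $1$.
The same is true for $m_{\la\mu}(q)$, and so the two sides are equal.
\end{proof}

\subsection{Conjectures of Etingof--Schedler and Proudfoot}
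\label{subsec:co}

Write $\la=\la_1+\dots+\la_n$ as a sum of fundamental weights. Let $\wt Y$ be the convolution of the Schubert varieties
$Y_{\la_1},\dots,Y_{\la_n}$, let $\pi:\wt Y\to Y_{\la}$ be the natural map, and set $\wt X=\pi^{-1}(X^{\la}_{\mu})$.
By \cite[Theorem~2.9]{kwwy:ys}, the following conditions are equivalent:
\begin{enumerate}
\item[(i)] the slice $X^{\la}_{\mu}$ has a symplectic resolution;
\item[(ii)] the map $\pi:\wt X\to X^{\la}_{\mu}$ is a symplectic resolution;
\item[(iii)] whenever $\mu$ is written as a sum of weights of the modules $E_{\la_1},\dots,E_{\la_n}$, one from each module, all these weights are extremal.
\end{enumerate}
They hold if all $\la_a$ are minuscule, and in particular for all slices in type $A$.

\begin{cor}\label{cor:es}
If the slice $X=X^{\la}_{\mu}$ has a symplectic resolution, then
\[
M(X)\cong\pi_*\om_{\wt X}\qquad\text{and}\qquad\HP_0(X)\cong{\rm H}^{\dim X}(\wt X).
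\]
The dimension of $\HP_0(X)$ is the multiplicity of $E_{\mu}$ in $E_{\la_1}\ot\dots\ot E_{\la_n}$.
\end{cor}

\begin{proof}
Set $E=E_{\la_1}\ot\dots\ot E_{\la_n}$. The direct image of the intersection cohomology module of $\wt Y$ is the convolution of the
$\IC_{\la_a}$, which contains $\IC_{\nu}$ with multiplicity $[E:E_{\nu}]$. Restricting to $U\times X$ we find
\[
\pi_*\om_{\wt X}\cong\bigoplus_{\mu\leqslant\nu\leqslant\la}\IC(X^{\nu}_{\mu})^{\oplus\,[E:E_{\nu}]}.
\]
As a $\g$-module, $W(\la_a)$ is the direct sum of $E_{\la_a}$ and of irreducible modules with smaller highest weights. All weights of the latter are
non-extremal weights of $E_{\la_a}$. By fact (c) and condition (iii), we get $W(\la)\cong E\oplus E'$, where $\mu$ is not a weight of $E'$.
Hence $E'$ contains no $E_{\nu}$ with $\nu\geqslant\mu$, and the first isomorphism follows from \eqref{mdec}. The dimension formula follows
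from \eqref{hilb}. The second isomorphism is obtained from the first by taking the degree zero cohomology of the direct
image to a point; see \cite{es:pt}.
\end{proof}

The symplectic dual of $X^{\la}_{\mu}$ is the affine quiver variety $\mathfrak M_0(\la,\mu)$ for the Dynkin diagram of $\g$,
with the framing $\la$ and the dimension vector $\la-\mu$; see \cite{bfn:cb}.

\begin{cor}\label{cor:pr}
For all dominant $\mu\leqslant\la$ and all $n\geqslant0$ we have
\[
\dim\HP_0(X^{\la}_{\mu})_n=\dim\IH^{2n}\big(\mathfrak M_0(\la,\mu)\big).
\]
\end{cor}

\begin{proof}
Let $\mathfrak L(\la,\eta)$ be the central fiber of the smooth quiver variety with the dimension vector $\la-\eta$. This variety has dimension
$2d_{\eta}$, where $d_{\eta}=\big((\la,\la)-(\eta,\eta)\big)/2$. By a theorem of R.~Kodera and K.~Naoi~\cite{kn:ls},
the weight $\eta$ subspace of $W(\la)_j$ is isomorphic to the homology of $\mathfrak L(\la,\eta)$ in degree $2(d_{\eta}-j)$.
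On the other hand, H.~Nakajima's form of the decomposition theorem \cite[Sec.~15]{n:qv} gives
\[
\dim{\rm H}_{2(d_{\eta}-j)}\big(\mathfrak L(\la,\eta)\big)=
\sum_{\nu\leqslant\la}n_{\nu}(\eta)\,\dim\IH^{2(d_{\nu}-j)}\big(\mathfrak M_0(\la,\nu)\big).
\]
The characters of the $E_{\nu}$ are linearly independent. Therefore $[W(\la)_j:E_{\mu}]$ equals the dimension of
$\IH^{2(d_{\mu}-j)}\big(\mathfrak M_0(\la,\mu)\big)$, and the claim follows from \eqref{hilb}.
\end{proof}

The next corollary applies, in particular, to the truncated shifted Yangians, for all values of their parameters.

\begin{cor}\label{cor:qu}
Let $A$ be a filtered quantization of the graded Poisson algebra $\CC[X^{\la}_{\mu}]$. Then
\[
\dim A/[A,A]\leqslant\big[W(\la):E_{\mu}\big].
\]
The same bound holds for the number of finite-dimensional irreducible $A$-modules.
\end{cor}

\begin{proof}
The associated graded space of $A/[A,A]$ is a quotient of $\HP_0(X^{\la}_{\mu})$. The characters of non-isomorphic
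irreducible modules are linearly independent functions on $A/[A,A]$.
\end{proof}

\begin{example}\label{ex:a}
Let $\g=\mathfrak{sl}_N$, and regard $\mu\leqslant\la$ as partitions of the same number. By \cite{cl:wd}, the graded multiplicity of
$E_{\mu}$ in $W(\la)$ is the Kostka--Foulkes polynomial $K_{\mu'\la'}(q)$ for the conjugate partitions. So the Hilbert series of
$\HP_0(X^{\la}_{\mu})$ is $q^{d}K_{\mu'\la'}(q^{-1})$. For $\la=(n)$ and $\mu=(n-1,1)$ the slice is the surface $xy=z^n$, and we get
$1+q+\dots+q^{n-2}$, the Hilbert series of its Jacobi ring. For $\la=(n)$ and any $\mu$ the slice is a Slodowy slice in the nilpotent cone of
$\mathfrak{sl}_n$; gradings on the Poisson homology of such varieties were determined in \cite{bs:fs}.
\end{example}

\subsection{Traces from the Feigin--Frenkel center}
\label{subsec:ff}

Finally, consider the case $\mu=0$. Here $H$ is the basic representation with the highest vector $v_0$, and $\Xc$ is the group with the Lie algebra
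$\dg_-$. Identify the vacuum modules with $\U(t^{-1}\g[t^{-1}])$, and regard elements of this algebra as distributions on
$\Xc$ supported at the identity.

\begin{cor}\label{cor:ff}
The map $S\mapsto S\,v_0$ is a bijection from $\z(\wh\g)$ onto $H^{\g}$. A distribution $S\in\z(\wh\g)$ annihilates the ideal of
$X^{\la}_0$ if and only if $S\,v_0\in D(\la)$. The distributions obtained in this way are exactly the Poisson traces on $X^{\la}_0$.
\end{cor}

\begin{proof}
Trivialize $\Lc$ on $\Xc$ by the section dual to $v_0$. Then a section $\si$ becomes the function $g\mapsto\si(g\,v_0)$, and $p$ becomes the
evaluation of a distribution on the constant function $1$. Hence $\Phi(S)(\si)=\si(S\,v_0)$, and the first two claims follow from
Theorem~\ref{thm:phi}.

The induced trivialization of $\om_X\cong\Lc^{-h}$ on $X=X^{\la}_0$ differs from the Liouville form by an
invertible function, and such a function on the cone $X$ is constant. So the isomorphism $\z^0_{\la}\cong\HP_0(X)^*$ of Proposition~\ref{prop:tr} takes $S$ to
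a fixed nonzero multiple of the distribution $S$.
\end{proof}

Thus the Feigin--Frenkel center is the union of the finite-dimensional spaces of Poisson traces on the varieties $X^{\la}_0$.
For $\g=\mathfrak{sl}_2$ and $\la=n\al$, where $\al$ is the positive root, the dimension of this space is the $n$-th Catalan number.

\begin{remark}\label{rem:nsl}
The assumption that $\g$ is simply laced enters in two essential ways. One is the Frenkel--Kac formula, which makes the characters in
\eqref{branch} and Proposition~\ref{prop:cri} agree. The other is the symmetry between $m$ and $n$ in the proof of Lemma~\ref{lem:weyl}, which fails for
short roots. We do not know the analogue of \eqref{hilb} in types $B$, $C$, $F$ and $G$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{acl:wa}
T.~Arakawa, T.~Creutzig and A.~Linshaw,
{\it $W$-algebras as coset vertex algebras},
Invent. Math. {\bf 218} (2019), 145--195.

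\bibitem{bd:qh}
A.~Beilinson and V.~Drinfeld,
{\it Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem{bs:fs}
G.~Bellamy and T.~Schedler,
{\it Filtrations on Springer fiber cohomology and Kostka polynomials},
Lett. Math. Phys. {\bf 108} (2018), 679--698.

\bibitem{bfn:cb}
A.~Braverman, M.~Finkelberg and H.~Nakajima,
{\it Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian},
Adv. Theor. Math. Phys. {\bf 23} (2019), 75--166.

\bibitem{cl:wd}
V.~Chari and S.~Loktev,
{\it Weyl, Demazure and fusion modules for the current algebra of $\mathfrak{sl}_{r+1}$},
Adv. Math. {\bf 207} (2006), 928--960.

\bibitem{ek:ql5}
P.~Etingof and D.~Kazhdan,
{\it Quantization of Lie bialgebras, V: Quantum vertex operator algebras},
Selecta Math. (N.S.) {\bf 6} (2000), 105--130.

\bibitem{es:pt}
P.~Etingof and T.~Schedler,
{\it Poisson traces and $D$-modules on Poisson varieties},
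Geom. Funct. Anal. {\bf 20} (2010), 958--987.

\bibitem{es:tw}
P.~Etingof and T.~Schedler,
{\it Traces on finite $W$-algebras},
Transform. Groups {\bf 15} (2010), 843--850.

\bibitem{es:sp}
P.~Etingof and T.~Schedler,
{\it Poisson traces for symmetric powers of symplectic varieties},
Int. Math. Res. Not. (2014), 3396--3438.

\bibitem{es:su}
P.~Etingof and T.~Schedler,
{\it Poisson traces, $D$-modules, and symplectic resolutions},
Lett. Math. Phys. {\bf 108} (2018), 633--678.

\bibitem{ff:ak}
B.~Feigin and E.~Frenkel,
{\it Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras},
Int. J. Mod. Phys. A {\bf 7}, Suppl. 1A (1992), 197--215.

\bibitem{fl:wm}
G.~Fourier and P.~Littelmann,
{\it Weyl modules, Demazure modules, KR-modules, crystals, fusion products and limit constructions},
Adv. Math. {\bf 211} (2007), 566--593.

\bibitem{f:lc}
E.~Frenkel,
{\it Langlands correspondence for loop groups},
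Cambridge University Press, Cambridge, 2007.

\bibitem{fg:dm}
E.~Frenkel and D.~Gaitsgory,
{\it $D$-modules on the affine Grassmannian and representations of affine Kac--Moody algebras},
Duke Math. J. {\bf 125} (2004), 279--327.

\bibitem{fk:br}
I.~Frenkel and V.~Kac,
{\it Basic representations of affine Lie algebras and dual resonance models},
Invent. Math. {\bf 62} (1980), 23--66.

\bibitem{hk:ih}
R.~Hotta and M.~Kashiwara,
{\it The invariant holonomic system on a semisimple Lie algebra},
Invent. Math. {\bf 75} (1984), 327--358.

\bibitem{j:kf}
J.~C.~Jantzen,
{\it Kontravariante Formen auf induzierten Darstellungen halbeinfacher Lie-Algebren},
Math. Ann. {\bf 226} (1977), 53--65.

\bibitem{jkmy:cq}
N.~Jing, S.~Ko\v{z}i\'{c}, A.~Molev and F.~Yang,
{\it Center of the quantum affine vertex algebra in type $A$},
J. Algebra {\bf 496} (2018), 138--186.

\bibitem{kk:sr}
V.~Kac and D.~Kazhdan,
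{\it Structure of representations with highest weight of infinite-dimensional Lie algebras},
Adv. Math. {\bf 34} (1979), 97--108.

\bibitem{ktwwy:hw}
J.~Kamnitzer, P.~Tingley, B.~Webster, A.~Weekes and O.~Yacobi,
{\it Highest weights for truncated shifted Yangians and product monomial crystals},
J. Comb. Algebra {\bf 3} (2019), 237--303.

\bibitem{kwwy:ys}
J.~Kamnitzer, B.~Webster, A.~Weekes and O.~Yacobi,
{\it Yangians and quantizations of slices in the affine Grassmannian},
Algebra Number Theory {\bf 8} (2014), 857--893.

\bibitem{kn:ls}
R.~Kodera and K.~Naoi,
{\it Loewy series of Weyl modules and the Poincar\'e polynomials of quiver varieties},
Publ. Res. Inst. Math. Sci. {\bf 48} (2012), 477--500.

\bibitem{k:km}
S.~Kumar,
{\it Kac--Moody groups, their flag varieties and representation theory},
Birkh\"auser, Boston, 2002.

\bibitem{l:cm}
P.~Littelmann,
{\it Contracting modules and standard monomial theory for symmetrizable Kac--Moody algebras},
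J. Amer. Math. Soc. {\bf 11} (1998), 551--567.

\bibitem{l:sc}
G.~Lusztig,
{\it Singularities, character formulas, and a $q$-analog of weight multiplicities},
Ast\'erisque {\bf 101--102} (1983), 208--229.

\bibitem{mv:gl}
I.~Mirkovi\'c and K.~Vilonen,
{\it Geometric Langlands duality and representations of algebraic groups over commutative rings},
Ann. of Math. (2) {\bf 166} (2007), 95--143.

\bibitem{mv:qv}
I.~Mirkovi\'c and M.~Vybornov,
{\it On quiver varieties and affine Grassmannians of type $A$},
C. R. Math. Acad. Sci. Paris {\bf 336} (2003), 207--212.

\bibitem{n:qv}
H.~Nakajima,
{\it Quiver varieties and finite dimensional representations of quantum affine algebras},
J. Amer. Math. Soc. {\bf 14} (2001), 145--238.

\bibitem{p:hp}
N.~Proudfoot,
{\it Hypertoric Poisson homology in degree zero},
Algebr. Geom. {\bf 1} (2014), 261--270.

\bibitem{ps:pd}
N.~Proudfoot and T.~Schedler,
{\it Poisson--de Rham homology of hypertoric varieties and nilpotent cones},
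Selecta Math. (N.S.) {\bf 23} (2017), 179--202.

\bibitem{r:gp}
S.~Raskin,
{\it A geometric proof of the Feigin--Frenkel theorem},
Represent. Theory {\bf 16} (2012), 489--512.

\bibitem{ze:ce}
K.~Zeng,
{\it Chiral extensions of cotangent Yangian},
arXiv:2610.10202.

\bibitem{z:ad}
X.~Zhu,
{\it Affine Demazure modules and $T$-fixed point subschemes in the affine Grassmannian},
Adv. Math. {\bf 221} (2009), 570--600.

\bibitem{z:ia}
X.~Zhu,
{\it An introduction to affine Grassmannians and the geometric Satake equivalence},
in: Geometry of moduli spaces and representation theory, IAS/Park City Math. Ser. {\bf 24},
Amer. Math. Soc., Providence, RI, 2017, pp.~59--154.

\end{thebibliography}

\end{document}
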